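\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\hSLE}{hSLE}
\DeclareMathOperator{\free}{free}
\newcommand{\hF}{{}_2F_1}
\newcommand{\eps}{\epsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LC}{\mathcal{C}}
\newcommand{\LF}{\mathcal{F}}
\newcommand{\LH}{\mathcal{H}}
\newcommand{\LK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cond}{\,|\,}

\begin{document}

\title{Interfaces and Crossing Formulas for the Critical Planar Ising Model\\ with Several Free Sides}
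\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the critical Ising model in a topological rectangle with two, three or four free sides. Wu proved that, when the top and the bottom are $\ominus$, the two interfaces bounding a vertical $\ominus$ crossing converge, and identified the limit of an interface that runs along a $\oplus$ side. We identify the limit along a free side. Its drift is given by a bilinear combination of two hypergeometric functions, and the underlying SLE identity holds for all $\kappa\in(0,4)$. We then compute the limiting crossing probability when two opposite sides, three sides, or all four sides are free. The last result is the analogue of Cardy's formula for Ising spin clusters with free boundary condition.
\end{abstract}

\section{Introduction}

The interfaces of the critical planar Ising model have conformally invariant scaling limits: $\SLE_3$ for Dobrushin boundary condition \cite{CDCHKS}, and $\SLE_3(-3/2;-3/2)$ in the presence of a free arc \cite{HK,Izy,BDCH}. Wu \cite{Wu16} considered a quad $(\Omega;x^L,x^R,y^R,y^L)$ with $\ominus$ on the bottom $(x^Lx^R)$ and on the top $(y^Ry^L)$, and with $\xi^L,\xi^R\in\{\oplus,\free\}$ on the left side $(y^Lx^L)$ and the right side $(x^Ry^R)$. Given a vertical crossing of $\ominus$, the two interfaces converge to a pair $(\eta^L;\eta^R)$ in which each curve $\eta^q$ is an $\SLE_3(\rho^q)$ given the other. Here
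\begin{equation}\label{eqn::rho}
\rho^q=0\ \text{ if }\xi^q=\oplus,\qquad \rho^q=-3/2\ \text{ if }\xi^q=\free,\qquad q\in\{L,R\}.
\end{equation}
Such a pair exists for all $\kappa\le4$ and $\rho^L,\rho^R>-2$. For $\kappa<4$, the marginal law of $\eta^L$ is identified in \cite{Wu16} only when $\rho^L=0$, where it is the hypergeometric SLE, $\hSLE_\kappa(\rho^R)$. Thus neither marginal is identified when both vertical sides are free. The probability of the conditioning event is not computed there either.

We obtain both, and we also compute the crossing probability when three or four sides are free. For four free sides, this probability was studied numerically by Langlands, Lewis and Saint-Aubin \cite{LLS}. Benoist, Duminil-Copin and Hongler \cite{BDCH} proved that it has a conformally invariant limit, without finding a formula.

We begin with the SLE statement. For $\kappa\in(0,4)$ and $\rho>-2$, set
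\begin{gather}
F(z)=\hF\Big(\frac{2\rho+4}{\kappa},1-\frac4\kappa,\frac{2\rho+8}{\kappa};z\Big),\qquad
\hat F(s)=\hF\Big(-\frac{\rho+2}{2},1-\frac\kappa4,3-\frac\kappa2;1-s\Big),\notag\\
\Phi(z,s)=F(z)\hat F(s)+\frac{2\kappa}{(4-\kappa)(\rho+2)}\,z(1-s)F'(z)\hat F'(s).\label{eqn::Phi}
\end{gather}
For $0<x<y$, we denote by $\hSLE_\kappa(-\kappa/2;\rho)$, in $\HH$ from $0$ to $\infty$ with marked points $(x,y)$, the Loewner chain driven by
\begin{equation}\label{eqn::sde}
dW_t=\sqrt\kappa\,dB_t+\left(\frac{-\kappa/2}{W_t-V_t}+\frac{\rho+2}{W_t-V^x_t}-\frac{\rho+2}{W_t-V^y_t}
-\kappa\,\frac{\partial_z\Phi}{\Phi}(Z_t,S_t)\,\frac{1-Z_t}{V^y_t-W_t}\right)dt.
\end{equation}
Here $V_t\le W_t<V^x_t<V^y_t$, the processes $V,V^x,V^y$ are the Loewner flows of $0_-,x,y$, and
\begin{equation}\label{eqn::ZS}
Z_t=\frac{V^x_t-W_t}{V^y_t-W_t},\qquad S_t=\frac{V^x_t-V_t}{V^y_t-V_t}.
\end{equation}
In other quads the process is defined by conformal image.

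\begin{theorem}\label{thm::sle}
Fix $\kappa\in(0,4)$, $\rho>-2$ and $0<x<y$.
\begin{itemize}
\item (Existence and Reversibility) The function $\Phi$ is positive for $0<z\le s<1$. Equation \eqref{eqn::sde} has a solution for all time, which is unique in law. It is generated by a continuous transient simple curve, and the map $w\mapsto xy/\overline w$ sends the law of this curve to the law of its time reversal.
\item (Identification) For the pair $(\eta^L;\eta^R)$ with parameters $\rho^L=-\kappa/2$ and $\rho^R=\rho$, the marginal law of $\eta^L$ is $\hSLE_\kappa(-\kappa/2;\rho)$ with marked points $(x^R,y^R)$.
\end{itemize}
\end{theorem}

At $\kappa=3$, the weight $-\kappa/2$ is exactly that of a free side, so the identification now covers all four boundary conditions. Throughout the paper, we write
\[\Delta(z)=z(1-z),\qquad I(z)=\int_0^z\Delta(t)^{-1/3}dt,\qquad\text{so that}\quad I(1)=\frac{\Gamma(2/3)^2}{\Gamma(4/3)}.\]
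We denote by $\LC_\delta$ the event that a path of $\ominus$ joins the bottom to the top of a discrete quad $\Omega_\delta$ approximating $\Omega$. The lattice conventions are given in Section \ref{subsec::ising}.

\begin{theorem}\label{thm::interface}
Consider the critical Ising model in $\Omega_\delta$ with $\ominus$ on the bottom and the top, $\xi^L=\free$ and $\xi^R\in\{\oplus,\free\}$. Conditioned on $\LC_\delta$, the interface $\eta^L_\delta$ from $x^L_\delta$ to $y^L_\delta$ converges weakly to $\hSLE_3(-3/2;\rho^R)$ with marked points $(x^R,y^R)$, where $\rho^R$ is given by \eqref{eqn::rho}. When $\xi^R=\free$, the function $\Phi$ in the drift is
\begin{equation}\label{eqn::Phi_ising}
\Phi(z,s)=\frac{2\sqrt2}{9}\cdot\frac{(z+\sqrt s)\,I(z)+3\Delta(z)^{2/3}}{z^{2/3}\,(1+\sqrt s)^{1/2}}.
\end{equation}
\end{theorem}

The \emph{cross-ratio} of a quad is the number $z\in(0,1)$ for which the quad is conformally equivalent to $(\HH;0,z,1,\infty)$. Let $K(t)=\frac\pi2\hF(\frac12,\frac12,1;t)$ be the complete elliptic integral with parameter $t$, and set
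\begin{equation}\label{eqn::R}
R(z)=\frac{3}{2\pi}\left(K(1-z)\int_0^z\frac{(1-2t)K(t)}{\sqrt{t(1-t)}}\,dt+K(z)\int_z^1\frac{(1-2t)K(1-t)}{\sqrt{t(1-t)}}\,dt\right).
\end{equation}

\begin{theorem}\label{thm::crossing}
Consider the critical Ising model in discrete quads approximating a quad of cross-ratio $z$. As $\delta\to0$, the probability of $\LC_\delta$ has the following limit.
\begin{itemize}
\item (Two free sides) If the bottom and the top are $\ominus$ and the other sides are free, the limit is
\begin{equation}\label{eqn::f2}
f_2(z)=\frac1{I(1)}\left(I(z)+\frac{3z^{1/6}(1-z)^{2/3}}{1+\sqrt z}\right).
\end{equation}
\item (Three free sides) If the bottom is $\ominus$ and the other sides are free, the limit is
\begin{equation}\label{eqn::f3}
f_3(z)=\frac1{I(1)}\Big(I(z)+\Delta(z)^{2/3}\,\hF\big(1,\tfrac54,\tfrac74;1-z\big)\Big).
\end{equation}
\item (Four free sides) If the whole boundary is free, the limit is
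\begin{equation}\label{eqn::f4}
f_4(z)=\frac1{I(1)}\Big(I(z)+\Delta(z)^{1/6}R(z)\Big).
\end{equation}
\end{itemize}
\end{theorem}

The last two formulas are special cases of a hitting formula for $\SLE_3(-3/2;-3/2)$ with general force points, Proposition \ref{prop::hitting}. Our computations rely on the weight $-\kappa/2$, and we do not identify the marginal law of $\eta^L$ for general $\rho^L$.

\smallbreak
\noindent\textbf{Outline and relation to previous work.}
Section \ref{sec::pre} collects the facts we need about SLE. We prove Theorem \ref{thm::sle} in Section \ref{sec::hsle}, the hitting formula in Section \ref{sec::hitting}, and Theorems \ref{thm::interface} and \ref{thm::crossing} in Section \ref{sec::ising}. All convergence theorems for lattice curves are quoted, in Section \ref{subsec::ising}. Our contribution is the computation of the limits.

Hypergeometric variants of SLE appear in \cite{Zha,Wu16,Wu20}. For alternating $\oplus/\ominus$ arcs, the interfaces and their connection probabilities are treated in \cite{BPW,PW}, and \cite{Wu20,Liu} treat settings with one free arc. Izyurov \cite{Izy} found the local limit of the \emph{unconditioned} interface for any number of free arcs, which we use to prove \eqref{eqn::f2}. Crossing formulas with no free side (see also \cite{BBK}), one free side, or two adjacent free sides can be found in \cite{Izy}. Theorem \ref{thm::crossing} covers the three remaining arrangements of free sides, for which, to our knowledge, no formula was known. The closest earlier work on \eqref{eqn::f4} is by Lapalme and Saint-Aubin \cite{LSA}. They predicted a sixth-order differential equation from conformal field theory, and selected a solution by a three-parameter numerical fit. We compare \eqref{eqn::f4} with their data in Remark \ref{rem::checks}.

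Several known ideas guided the computations. A force point of weight $-\kappa/2$ behaves like the starting point of an $\SLE_{16/\kappa}$, see \cite{Dub07,Dub09}. Together with the Coulomb gas integrals of \cite{DF}, this suggested the form of our martingales. Equation \eqref{eqn::Phi_pde} is a deformation of one of Kaneko's equations \cite{Kan}. Merging marked points to obtain an ordinary differential equation is known as fusion; see \cite{Dub15}, and \cite{Cai} for a recent application to loop ensembles. Recovering a connection probability from conditional laws is in the spirit of \cite{MW}. The proofs below verify all the differential identities directly.

\section{Preliminaries}\label{sec::pre}

\subsection{Hypergeometric functions}
We refer to \cite[Chapter 15]{AS}. With $\theta=z\partial_z$, the function $\hF(\alpha,\beta,\gamma;z)$ is annihilated by
\begin{equation}\label{eqn::euler}
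\LH=z(1-z)\partial_z^2+\big(\gamma-(\alpha+\beta+1)z\big)\partial_z-\alpha\beta=z^{-1}\theta(\theta+\gamma-1)-(\theta+\alpha)(\theta+\beta),
\end{equation}
and so is $\hF(\alpha,\beta,\alpha+\beta+1-\gamma;1-z)$. If $\gamma>0$ and $\gamma-\alpha-\beta>1$, then $\hF(\alpha,\beta,\gamma;\cdot)$ is $C^1$ on $[0,1]$, and its value at $1$ is $\Gamma(\gamma)\Gamma(\gamma-\alpha-\beta)/(\Gamma(\gamma-\alpha)\Gamma(\gamma-\beta))$.

\subsection{Loewner chain}
A Loewner chain with driving function $W$ is defined by $\partial_tg_t=2/(g_t-W_t)$ and $g_0(w)=w$. Suppose that $W_0=0$. Let $V_t$ be the supremum of $g_t(v)$ over real $v$ to the left of the hull. For fixed $t$, it depends continuously on $W|_{[0,t]}$ in the uniform norm. Indeed, lower semicontinuity follows from the Loewner equation. Upper semicontinuity follows by normal families, because $(-\infty,V_t)$ is the largest half-line across which $g_t^{-1}$ extends by Schwarz reflection.

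For $0<x<y$, write $V^x_t=g_t(x)$ and $V^y_t=g_t(y)$, define $Z_t$ by \eqref{eqn::ZS}, and set
\[J_t=\frac{g_t'(x)g_t'(y)}{(g_t(y)-g_t(x))^2}.\]
Suppose that the chain is generated by a transient simple curve $\eta$ that avoids $(0,\infty)$. Then, as $t\to\infty$,
\begin{equation}\label{eqn::terminal}
Z_t\to1,\qquad J_t\downarrow J_\infty:=\frac{g'(x)g'(y)}{(g(y)-g(x))^2}>0,
\end{equation}
where $g$ maps the component of $\HH\setminus\eta$ adjacent to $[x,y]$ conformally onto $\HH$. The second limit follows from Carath\'eodory convergence. For the first, a path in $\HH\setminus\eta[0,t]$ from $[x,y]$ to $g_t^{-1}((-\infty,W_t))$ must meet $\eta[t,\infty)$. Hence the extremal distance between these two arcs tends to infinity.

\subsection{$\SLE_\kappa(\rho)$ and pairs of curves}\label{subsec::sle}
Let $\kappa\in(0,4)$ and $\rho_1,\rho_2>-2$. The process $\SLE_\kappa(\rho_1;\rho_2)$ is driven by
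\[dW_t=\sqrt\kappa\,dB_t+\sum_{j=1,2}\frac{\rho_j\,dt}{W_t-V^j_t},\qquad dV^j_t=\frac{2\,dt}{V^j_t-W_t},\qquad V^1_t\le W_t\le V^2_t.\]
We use the following standard facts.
\begin{itemize}
\item The integrated equations have a solution, which is unique in law and Markov. The integrals converge absolutely, and the times at which $W$ meets a force point have zero Lebesgue measure. The chain is generated by a continuous transient simple curve \cite{MS1}.
\item An $\SLE_\kappa(\rho_1)$ from $0$ with its force point on the left avoids $(0,\infty)$. It is reversible when the force point is $0_-$ \cite{MS2}.
\item An $\SLE_3(-3/2;-3/2)$ hits $\R$ arbitrarily far from its starting point, since $-3/2<\kappa/2-2$; see \cite[Lemma 15]{Dub09} and \cite{MS1}.
\end{itemize}

\begin{theorem}[{\cite[Theorem 1.2 and Section 4.2]{Wu16}}]\label{thm::wu_pair}
Fix $\kappa\in(0,4]$, $\rho^L,\rho^R>-2$ and a quad. There is a unique law on disjoint pairs $(\eta^L;\eta^R)$, with $\eta^q$ going from $x^q$ to $y^q$, such that each $\eta^q$ is an $\SLE_\kappa(\rho^q)$ in the complement of the other curve, the force points being $x^L_-$ and $x^R_+$. In $(\HH;0,x,y,\infty)$, the marginal law of $\eta^L$ is that of $\SLE_\kappa(\rho^L)$ with force point $0_-$, weighted by $J_\infty^b/\E[J_\infty^b]$, where $b=(\rho^R+2)(\rho^R+6-\kappa)/(4\kappa)$.
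\end{theorem}

\section{Hypergeometric SLE with a Force Point and Proof of Theorem \ref{thm::sle}}\label{sec::hsle}

By Theorem \ref{thm::wu_pair}, we need the conditional expectations of $J_\infty^b$ under $\SLE_\kappa(-\kappa/2)$. Fix $\kappa\in(0,4)$ and $\rho>-2$, and put
\[k=\frac4\kappa>1,\qquad a=\frac{\rho+2}\kappa>0,\qquad b=\frac{a(a+k-1)}{k}=\frac{(\rho+2)(\rho+6-\kappa)}{4\kappa}>0.\]
With $\alpha=2a$, $\beta=1-k$ and $\gamma=2a+k$, the functions in \eqref{eqn::Phi} are
\begin{gather*}
F(z)=\hF(\alpha,\beta,\gamma;z),\qquad \hat F(s)=\hF(-\alpha/k,-\beta/k,3-2/k;1-s),\\
\Phi(z,s)=\hat F(s)F(z)+\chi(s)\,\theta F(z),\qquad\text{where }\ \chi(s)=-\frac{k(1-s)\hat F'(s)}{\alpha\beta}.
\end{gather*}
Define
\begin{gather*}
u(z,s)=z^as^{-a/k}\,\Phi(z,s)/F(1),\\
\LL=z(1-z)\partial_z^2+\big(k+(k-2)z\big)\partial_z+\frac{1-s}{s-z}\,(z\partial_z+ks\partial_s)-kb\,\frac{1-z}{z}.
\end{gather*}

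\begin{lemma}\label{lem::u}
We have $\LL u=0$ for $0<z<s<1$. On $\{0<z\le s<1\}$, the function $u$ is bounded and tends to $1$ as $z\to1$.
\end{lemma}
\begin{proof}
The operator $z\partial_z+ks\partial_s$ annihilates $z^as^{-a/k}$. Conjugating the other terms of $\LL$ by $z^a$ gives the operator $\LH$ of \eqref{eqn::euler}. So $\LL u=0$ is equivalent to
\begin{equation}\label{eqn::Phi_pde}
(z-s)\LH\Phi=(1-s)(\theta+ks\partial_s)\Phi.
\end{equation}
Applying $\theta$ to $z\LH F=0$ gives $\LH\theta F=(\theta+\alpha)(\theta+\beta)F$, and therefore $z\LH\theta F=\theta(\theta+\gamma-1)F$. Thus the two sides of \eqref{eqn::Phi_pde} are
\begin{gather*}
\chi\cdot\big[(1-s)\theta^2F+(\gamma-1-(\alpha+\beta)s)\theta F-\alpha\beta sF\big],\\
(1-s)\big[\chi\,\theta^2F+(\hat F+ks\chi')\theta F+ks\hat F'F\big].
\end{gather*}
The coefficients of $\theta^2F$ agree, and those of $F$ agree by the definition of $\chi$. After substituting for $\chi$, the equality of the coefficients of $\theta F$ reads
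\[s(1-s)\hat F''+\Big(\frac{1-\gamma}k-\Big(1-\frac{\alpha+\beta}k\Big)s\Big)\hat F'-\frac{\alpha\beta}{k^2}\hat F=0.\]
This is the hypergeometric equation with parameters $(-\alpha/k,-\beta/k,(1-\gamma)/k)$. It is satisfied by $\hat F$, because $1+(\gamma-1-\alpha-\beta)/k=3-2/k$.

Next, $\gamma-\alpha-\beta=2k-1>1$ and $3-2/k+(\alpha+\beta)/k=2+(\alpha-1)/k>1$. Hence $F$ and $\hat F$ are $C^1$ on $[0,1]$, and $\Phi$ is continuous on $[0,1]^2$ with $\Phi(1,1)=F(1)>0$. The remaining claims follow, since $z^as^{-a/k}\le1$ for $z\le s\le1$.
\end{proof}

\begin{proposition}\label{prop::mart}
Let $\eta$ be an $\SLE_\kappa(-\kappa/2)$ in $\HH$ from $0$ to $\infty$ whose force point $V$ starts from $v\le0$, and let $0<x<y$. Then
\[M_t:=J_t^b\,u(Z_t,S_t)=\E\big[J_\infty^b\cond\eta[0,t]\big].\]
In particular, $0<u(z,s)\le1$ for $0<z\le s<1$.
\end{proposition}
\begin{proof}
Write $L_t=V^y_t-W_t$. We have $0<Z_t\le S_t<1$ and $W_t-V_t=L_t(S_t-Z_t)/(1-S_t)$. By It\^o's formula,
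\begin{gather*}
dZ_t=-\frac{1-Z_t}{L_t}\,dW_t+\frac{(1-Z_t)(2+(2-\kappa)Z_t)}{Z_tL_t^2}\,dt,\\
dS_t=\frac{2S_t(1-S_t)(1-Z_t)}{Z_t(S_t-Z_t)L_t^2}\,dt,\qquad dJ_t=-\frac{2J_t(1-Z_t)^2}{Z_t^2L_t^2}\,dt.
\end{gather*}
The function $u$ is smooth on $(0,1)^2$, including the diagonal, so It\^o's formula applies to $M$ at all times. For almost every $t$ we have $Z_t<S_t$, and the drift of $M$ equals
\[J_t^b\,\frac{\kappa(1-Z_t)}{2Z_tL_t^2}\,\LL u(Z_t,S_t)=0.\]
By Lemma \ref{lem::u} and \eqref{eqn::terminal}, $M$ is a bounded martingale that converges to $J_\infty^b$. At $t=0$, this gives $u(Z_0,S_0)=\E[(J_\infty/J_0)^b]\in(0,1]$. Every pair $0<z\le s<1$ arises as $(Z_0,S_0)$ for some $v,x,y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::sle}]
Proposition \ref{prop::mart} gives the positivity of $\Phi$. Take $v=0_-$, and let $\QQ$ be the law of $\SLE_\kappa(-\kappa/2)$ weighted by $J_\infty^b/M_0$. Its density process is $M_t/M_0$. By Girsanov's theorem, the driving function acquires the additional drift
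\[-\kappa\,\frac{1-Z_t}{L_t}\Big(\frac a{Z_t}+\frac{\partial_z\Phi}{\Phi}(Z_t,S_t)\Big),\]
so it solves \eqref{eqn::sde} for all time. The curve is continuous, transient and simple, because $\QQ$ is absolutely continuous with respect to $\SLE_\kappa(-\kappa/2)$.

For uniqueness, stop any solution at time $n$, or earlier if one of $Z_t$, $1-S_t$, $L_t$ drops to $1/n$. Up to this time the additional drift is bounded. Girsanov's theorem and the uniqueness of $\SLE_\kappa(-\kappa/2)$ show that the stopped law is the same as under $\QQ$. Under $\QQ$ these stopping times tend to infinity, so the solution has law $\QQ$.

The ratio $J_\infty/J_0$ is unchanged when the curve is mapped by $w\mapsto xy/\overline w$. Reversibility therefore follows from that of $\SLE_\kappa(-\kappa/2)$, as in the argument for $\hSLE$ in \cite{Wu16}. Finally, $\QQ$ is the marginal law of $\eta^L$ by Theorem \ref{thm::wu_pair}.
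\end{proof}

\section{Hitting Probabilities of $\SLE_3(-3/2;-3/2)$}\label{sec::hitting}

Let $0<z<1$ and $0\le s_1\le z\le s_2\le1$. Consider an $\SLE_3(-3/2;-3/2)$ in $\HH$ from $z$ to $\infty$ with force points $(s_1;s_2)$. Let $h(z;s_1,s_2)$ be the probability that it hits $[1,\infty)$ before $(-\infty,0]$. Put
\[X=s_1s_2,\qquad Y=(1-s_1)(1-s_2),\qquad \theta_X=X\partial_X,\qquad\theta_Y=Y\partial_Y.\]
With $(c)_n$ the Pochhammer symbol, define
\begin{equation}\label{eqn::G}
G(X,Y)=3\sum_{\substack{i,j\ge0\\ i+j\ge1}}\frac{(i+j-1)!\,(1/4)_{i+j}}{i!\,j!\,(3/4)_i\,(3/4)_j}\,X^iY^j,\qquad
\ell(z;s_1,s_2)=z\,\theta_YG-(1-z)\,\theta_XG.
\end{equation}
The series is a parameter derivative of Appell's $F_4$. Its coefficients are bounded by $\binom{i+j}{i}^2$ times a polynomial in $i+j$, so it converges for $\sqrt{|X|}+\sqrt{|Y|}<1$. This covers all $s_1<s_2$, because
\begin{equation}\label{eqn::cos}
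\sqrt X+\sqrt Y=\cos\big(\arcsin\sqrt{s_2}-\arcsin\sqrt{s_1}\big).
\end{equation}

\begin{proposition}\label{prop::hitting}
If $s_1<s_2$, then
\begin{equation}\label{eqn::h}
h(z;s_1,s_2)=\frac{I(z)+\Delta(z)^{-1/3}\ell(z;s_1,s_2)}{I(1)}.
\end{equation}
In particular, $h(z;0,z)=f_3(z)$. Moreover, $h(z;z,z)=f_4(z)$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop::hitting}---Distinct force points}
In this subsection a prime denotes $\partial_z$. Set
\[q=\Delta\cdot(1+\ell')-\tfrac13\Delta'\ell,\qquad D_j=\tfrac43\Delta(s_j)\partial_{s_j}.\]
Since $\ell$ is affine in $z$, the function $q$ is a polynomial of degree at most two in $z$.

\begin{lemma}\label{lem::identity}
For $s_1<s_2$, the following identity between rational functions of $z$ holds:
\begin{equation}\label{eqn::identity}
q'=\sum_{j=1,2}\frac{q+D_j\ell}{z-s_j}.
\end{equation}
\end{lemma}
\begin{proof}
Write $G_1=\theta_XG$, $G_2=\theta_YG$, $G_{12}=\theta_X\theta_YG$, and so on, and put $\Sigma=X+Y-1$. The coefficients $c_{ij}$ of $G$ are symmetric in $i,j$. They satisfy $c_{10}=1$ and
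\[(i+1)(4i+3)\,c_{i+1,j}=n(4n+1)\,c_{ij},\qquad n=i+j\ge1.\]
Therefore, with $\Lambda=3+G_1+G_2+4G_{11}+8G_{12}+4G_{22}$, we have
\begin{equation}\label{eqn::appell}
4G_{11}-G_1=X\Lambda,\qquad4G_{22}-G_2=Y\Lambda,\qquad3+2G_1+2G_2+8G_{12}=-\Sigma\Lambda.
\end{equation}
The third identity is obtained by subtracting the first two from the definition of $\Lambda$.

Let $\tilde z=1-z$ and $Q=(z-s_1)(z-s_2)$. Then
\[Q=X\tilde z^2+\Sigma z\tilde z+Yz^2,\qquad3q=G_1\tilde z^2+(3+2G_1+2G_2)z\tilde z+G_2z^2.\]
On functions of $(X,Y)$ we have $\Delta(s_j)\partial_{s_j}=(1-s_j)\theta_X-s_j\theta_Y$. After multiplication by $3Q$, equation \eqref{eqn::identity} thus becomes
\[3(Qq'-Q'q)-4\big[(\Sigma\tilde z+2Yz)\theta_X+(2X\tilde z+\Sigma z)\theta_Y\big](zG_2-\tilde zG_1)=0.\]
The left side is a quadratic form in $(\tilde z,z)$, with coefficients
\begin{align*}
\tilde z^2:&\qquad X(3+2G_1+2G_2+8G_{12})+\Sigma(4G_{11}-G_1),\\
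z\tilde z:&\qquad2Y(4G_{11}-G_1)-2X(4G_{22}-G_2),\\
z^2:&\qquad-Y(3+2G_1+2G_2+8G_{12})-\Sigma(4G_{22}-G_2).
\end{align*}
All three vanish by \eqref{eqn::appell}.
\end{proof}

\begin{proof}[Proof of \eqref{eqn::h}]
Let $\tilde h$ be the right side of \eqref{eqn::h}. Since $I(1)\tilde h'=\Delta^{-4/3}q$, Lemma \ref{lem::identity} says that
\begin{equation}\label{eqn::h_pde}
\Delta\tilde h''+\tfrac43\Delta'\tilde h'-\sum_{j=1,2}\frac{\Delta\tilde h'+D_j\tilde h}{z-s_j}=0.
\end{equation}
Let $T<\infty$ be the hitting time of $(-\infty,0]\cup[1,\infty)$. For $t<T$, set in this section
\[L_t=g_t(1)-g_t(0),\qquad Z_t=\frac{W_t-g_t(0)}{L_t},\qquad S^j_t=\frac{V^j_t-g_t(0)}{L_t}.\]
Then $0\le S^1_t\le Z_t\le S^2_t\le1$, and
\[dZ_t=\frac{\sqrt3}{L_t}\,dB_t+\Big(\frac{2\Delta'(Z_t)}{\Delta(Z_t)}-\sum_j\frac{3/2}{Z_t-S^j_t}\Big)\frac{dt}{L_t^2},\qquad
dS^j_t=\frac{2\Delta(S^j_t)}{\Delta(Z_t)(S^j_t-Z_t)}\,\frac{dt}{L_t^2}.\]
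In particular, $S^1$ is non-increasing and $S^2$ is non-decreasing. By \eqref{eqn::cos}, the corresponding point $(X,Y)$ stays in a deterministic compact subset of the domain of convergence of $G$.

For almost every $t<T$, the drift of $\tilde h(Z_t;S^1_t,S^2_t)$ is $3/(2L_t^2\Delta(Z_t))$ times the left side of \eqref{eqn::h_pde}. So this process is a local martingale. On the compact set above, $|G_1|\le CX\le CZ_t$ and $|G_2|\le CY\le C(1-Z_t)$. Hence
\[\big|I(1)\,\tilde h(Z_t;S^1_t,S^2_t)-I(Z_t)\big|\le2C\Delta(Z_t)^{2/3}.\]
As $t\uparrow T$, the process $Z_t$ tends to $1$ if the curve lands in $[1,\infty)$, and to $0$ otherwise. The local martingale is therefore bounded and has the same limit. Optional stopping gives $h=\tilde h$.

When $s_1=0$ and $s_2=z$, we have $X=0$, $Y=1-z$, $G_1=0$ and $G_2=Y\,\hF(1,\frac54,\frac74;Y)$. This gives $h(z;0,z)=f_3(z)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop::hitting}---Coinciding force points}
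The case $s_1=s_2$ lies on the boundary of the domain of convergence, so we first describe the singularity of $\ell$ there. Write $s_1=m-\eps$ and $s_2=m+\eps$, and regard $\ell$ as a function $\ell(z;m,\eps)$.

\begin{lemma}\label{lem::diagonal}
For each $m_0\in(0,1)$, there are functions $\ell_0,\ell_1$, affine in $z$ and analytic in $(m,\eps)$ near $(m_0,0)$, such that
\begin{equation}\label{eqn::split}
\ell=\ell_0+\eps^{-1/2}\ell_1\qquad\text{for small }\eps>0.
\end{equation}
Moreover, there is an absolute constant $C$ such that, for all $m\in(0,1)$,
\begin{equation}\label{eqn::bound}
\limsup_{\eps\to0}|\ell(m;m,\eps)|\le C\Delta(m)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
\textit{First}, we write $\ell$ as a single integral, by a classical device for $F_4$. For $t\in\R$, put $\zeta=m+\mathrm it$ and $w=X/\zeta+Y/(1-\zeta)$. Then
\[|w|\le\frac Xm+\frac Y{1-m}=1-\frac{\eps^2}{\Delta(m)},\qquad1-w=\frac{t^2+\eps^2}{\Delta(\zeta)}.\]
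Cauchy's beta integral gives
\[\frac1{2\pi}\int_\R\zeta^{-3/4-i}(1-\zeta)^{-3/4-j}\,dt=\frac{\Gamma(1/2)}{\Gamma(3/4)^2}\,\frac{(1/2)_{i+j}}{(3/4)_i(3/4)_j}.\]
By the binomial theorem, $G$ is thus a constant multiple of $\int_\R\Delta(\zeta)^{-3/4}\sum_{n\ge1}\frac{(1/4)_n}{n\,(1/2)_n}w^n\,dt$. We apply $\theta_X$ and $\theta_Y$ term by term, keeping the contour fixed. With an absolute constant $c$, this yields
\begin{equation}\label{eqn::integral}
\ell=c\int_\R\Delta(\zeta)^{-7/4}\,\Theta(w)\,\big[z\zeta Y-(1-z)(1-\zeta)X\big]\,dt,\qquad\Theta(w)=\hF\big(1,\tfrac54,\tfrac32;w\big).
\end{equation}
The function $\Theta$ is analytic off $[1,\infty)$. By \cite[(15.3.6)]{AS}, near $w=1$ it has the form $\Theta_0(w)+(1-w)^{-3/4}\Theta_1(w)$ with $\Theta_0,\Theta_1$ analytic. In particular, $|\Theta(w)|\le C|1-w|^{-3/4}$ in the unit disc.

\smallbreak
\textit{Second}, we prove \eqref{eqn::bound}. At $z=m$, the bracket in \eqref{eqn::integral} equals $\mathrm it(\Delta(m)-\eps^2)-\eps^2(2m-1)$. Also, $\eps^2\le\Delta(m)$ and $|\Delta(\zeta)|\ge\frac12(\Delta(m)^2+t^2)^{1/2}$. Hence
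\[|\ell(m;m,\eps)|\le C\int_\R\frac{\Delta(m)|t|+\eps^2}{(\Delta(m)^2+t^2)^{1/2}\,(t^2+\eps^2)^{3/4}}\,dt\le C'\Delta(m)^{1/2}+\frac{C'\eps^{3/2}}{\Delta(m)}.\]

\smallbreak
\textit{Finally}, we prove \eqref{eqn::split}. Fix a small $r>0$. For $|t|\ge r$ and complex $(m,\eps)$ close enough to $(m_0,0)$, the point $w$ stays in a compact subset of the unit disc. So this part of \eqref{eqn::integral} is analytic in $(m,\eps)$. The same holds for the contribution of $\Theta_0$ on $|t|\le r$. What remains has the form
\[\int_{-r}^r(t^2+\eps^2)^{-3/4}\sum_{n\ge0}A_n(z;m,\eps)\,t^n\,dt,\]
where the $A_n$ are affine in $z$, with analytic coefficients bounded by $C(2r)^{-n}$. Only even $n$ contribute. Split $[0,r]$ at $2\eps$, rescale the first piece, and expand $(1+\eps^2/t^2)^{-3/4}$ on the second. All the exponents $n-2l-1/2$ that arise are half-integers, so no logarithm appears:
\[\int_0^r\frac{t^n\,dt}{(t^2+\eps^2)^{3/4}}=c_n\eps^{n-1/2}+r^{n-1/2}\sum_{l\ge0}\binom{-3/4}{l}\frac{(\eps/r)^{2l}}{n-2l-1/2},\qquad|c_n|\le C2^n.\]
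Summing over $n$ gives \eqref{eqn::split}.
\end{proof}

\begin{proof}[Proof that $h(z;z,z)=f_4(z)$]
\textit{First}, we pass to the limit in \eqref{eqn::h}. By \eqref{eqn::bound}, we have $\ell_1(m;m,0)=0$ for all $m$. Hence $\eps^{-1/2}\ell_1=O(\eps^{1/2})$ for $|z-m|\le\eps$, locally uniformly in $m$. Write
\[\ell_0(z;m,0)=\mu(m)+\nu(m)(z-m).\]
Then $\mu(m)=\lim_{\eps\to0}\ell(m;m,\eps)$ is analytic on $(0,1)$, and $\tilde R:=\Delta^{-1/2}\mu$ is bounded by \eqref{eqn::bound}.

Start the SLE with both force points at $z$. For $0<t<T$ we have $S^1_t<S^2_t$, so the Markov property gives
\[h(z;z,z)=\E\big[h(Z_t;S^1_t,S^2_t);\,t<T\big]+O(\PP[T\le t]).\]
Let $t\to0$. Since $0\le h\le1$, bounded convergence and \eqref{eqn::h} yield
\[I(1)\,h(z;z,z)=I(z)+\Delta(z)^{-1/3}\mu(z)=I(z)+\Delta(z)^{1/6}\tilde R(z).\]

\smallbreak
\textit{Second}, we derive an equation for $\tilde R$. Clear the denominators in \eqref{eqn::identity} and insert \eqref{eqn::split}. The terms containing $\ell_1$ form $\eps^{-3/2}$ times an analytic function, and the other terms are analytic. The two groups must vanish separately. So $\ell_0$ satisfies \eqref{eqn::identity}, with $q$ replaced by $q_0=\Delta\cdot(1+\partial_z\ell_0)-\Delta'\ell_0/3$.

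The residues at $z=s_j$ in this identity vanish. Since $q_0$ is quadratic, the $j$th summand then equals $\partial_zq_0((z+s_j)/2)+D_j\partial_z\ell_0$. We obtain
\[(q_0+D_j\ell_0)\big|_{z=s_j}=0\quad(j=1,2),\qquad\quad\partial_zq_0\big|_{z=m}+(D_1+D_2)\partial_z\ell_0=0.\]
Add the first two equations and let $\eps\to0$, so that $D_1+D_2$ becomes $\frac43\Delta(m)\partial_m$. With primes now denoting $\partial_m$, the result is
\[\tfrac43\Delta\cdot(\mu'-\nu)+2\Delta\cdot(1+\nu)-\tfrac23\Delta'\mu=0,\qquad
\tfrac43\Delta\nu'+\Delta'\cdot\big(1+\tfrac23\nu\big)+\tfrac23\mu=0.\]
The first equation says that $\nu=-3-2\Delta^{1/2}\tilde R'$. Substituting this into the second gives
\begin{equation}\label{eqn::legendre}
(\Delta\tilde R')'-\tfrac14\tilde R=-\tfrac38\,\Delta'\Delta^{-1/2}.
\end{equation}

\smallbreak
\textit{Finally}, we solve \eqref{eqn::legendre}. The homogeneous equation has the solutions $K(m)$ and $K(1-m)$, and Legendre's relation reads
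\[\Delta(m)\big(K'(m)K(1-m)+K(m)K'(1-m)\big)=\pi/4,\]
where $K'$ is the derivative of $K$. By variation of constants, the function $R$ in \eqref{eqn::R} solves \eqref{eqn::legendre}. Recall that $K$ is continuous on $[0,1)$ and diverges logarithmically at $1$. It follows that $R$ is bounded, and that no nonzero homogeneous solution is bounded on $(0,1)$. Therefore $\tilde R=R$.
\end{proof}

\section{Ising Model and Proof of Theorems \ref{thm::interface} and \ref{thm::crossing}}\label{sec::ising}

\subsection{Ising model}\label{subsec::ising}
We consider the nearest-neighbor Ising model on the square lattice of mesh $\delta$, at inverse temperature $\frac12\log(1+\sqrt2)$. The limiting domain $\Omega$ is a Jordan domain. Approximation means that the boundaries converge as curves, together with the marked points. For four free sides, we use the discretization by $\Omega\cap\delta\Z^2$ of \cite{BDCH}.

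As in \cite{Wu16}, the interface from $x^L_\delta$ has $\ominus$ on its right and turns left at ambiguous vertices. The interface from $x^R_\delta$ follows the mirror rule. To trace an interface, one places non-interacting $\oplus$ spins outside the free arcs. In keeping with these rules, paths of $\ominus$ may take diagonal steps. We need four known results.

\begin{proposition}\label{prop::rsw}
There is a non-increasing function $c:(0,\infty)\to(0,1)$, with $c(L)\to1$ as $L\to0$, such that the following holds. Suppose that two opposite sides of a discrete quad are $\ominus$ or free, and are at extremal distance at most $L$. Then they are joined by a path of $\ominus$ with probability at least $c(L)$, for any boundary condition on the other sides.
\end{proposition}
Positivity is \cite[Corollary 1.7]{CDCH}, combined with monotonicity in the boundary condition. The limit as $L\to0$ follows in the usual way, by applying this bound successively in many disjoint sub-quads.

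\begin{theorem}[{\cite[Theorems 1.3 and 5.3]{Wu16}}]\label{thm::wu_ising}
\leavevmode
\begin{itemize}
\item[(a)] Let the bottom and the top be $\ominus$, and let $\xi^L,\xi^R\in\{\oplus,\free\}$. Conditioned on $\LC_\delta$, the pair $(\eta^L_\delta;\eta^R_\delta)$ converges weakly, together with its driving functions, to the pair of Theorem \ref{thm::wu_pair} with $\kappa=3$ and weights \eqref{eqn::rho}.\footnote{The last clause of \cite[Theorem 1.3]{Wu16} has $\xi^L$ and $\xi^R$ interchanged. By Theorem 1.2 there, $\hSLE_3(-3/2)$ is the limit of $\eta^L_\delta$ for $\xi^L=\oplus$ and $\xi^R=\free$.}
\item[(b)] With one $\ominus$ arc and one free arc, the interface converges weakly to $\SLE_3(-3/2)$, with the force point next to the starting point on the free side.
\end{itemize}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1 and Corollary 5]{BDCH}}]\label{thm::bdh}
With free boundary condition, the probability of $\LC_\delta$ converges. The limit is the probability that an $\SLE_3(-3/2;-3/2)$ from $x^R$ to $y^L$, with force points $(x^R_-;x^R_+)$, hits the top before the left side.
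\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{Izy}}]\label{thm::izyurov}
Let discrete domains with five marked points converge in the Carath\'eodory sense to a domain conformally equivalent to $(\HH;v,w,x,y,\infty)$, where $v<w<x<y$. Impose $\oplus$ on $(v,w)$, $\ominus$ on $(w,x)\cup(y,\infty)$, and free boundary condition elsewhere. Stop the interface from $w$ at a cross-cut that separates $w$ from the other marked points. Then its driving function converges in law to the correspondingly stopped solution of $dW_t=\sqrt3\,dB_t+D(V_t,W_t,V^x_t,V^y_t)\,dt$, where
\[D(v,w,x,y)=-\frac{3/2}{w-v}-\frac{3/2}{w-x}-\frac{3/2}{w-y}+3\left(w-\frac{x\sqrt{y-v}+y\sqrt{x-v}}{\sqrt{y-v}+\sqrt{x-v}}\right)^{-1}.\]
\end{theorem}
Up to a reflection, a spin flip and the choice of the point sent to infinity, this is the five-point example $+/-/\free/+/\free$ of \cite{Izy}.

\subsection{Proof of Theorem \ref{thm::interface}}
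\begin{proof}[Proof of Theorem \ref{thm::interface}]
The convergence follows from Theorem \ref{thm::wu_ising}(a) and Theorem \ref{thm::sle} with $\kappa=3$. It remains to prove \eqref{eqn::Phi_ising}. For $\rho=-3/2$, we have $F(z)=\hF(\frac13,-\frac13,\frac53;z)$ and $\hat F(s)=\hF(-\frac14,\frac14,\frac32;1-s)$. By \cite[(15.1.10)]{AS},
\[\hat F(s)=\frac{\sqrt2\,(2+\sqrt s)}{3(1+\sqrt s)^{1/2}},\qquad\text{and hence}\qquad\chi(s)=12(1-s)\hat F'(s)=\frac{\sqrt2\,(1-\sqrt s)}{(1+\sqrt s)^{1/2}}.\]
Therefore
\[\Phi=\frac{\sqrt2}{(1+\sqrt s)^{1/2}}\Big(\big(\theta+\tfrac23\big)F-\sqrt s\,\big(\theta-\tfrac13\big)F\Big).\]
Comparing power series gives
\begin{align*}
\big(\theta-\tfrac13\big)F&=-\tfrac13\,\hF\big(\tfrac13,\tfrac23,\tfrac53;z\big)=-\tfrac29z^{-2/3}I(z),\\
\big(\theta+\tfrac23\big)F&=\tfrac23\,\hF\big(\tfrac13,-\tfrac13,\tfrac23;z\big)=\tfrac23(1-z)^{2/3}+\tfrac29z^{1/3}I(z).
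\end{align*}
These identities yield \eqref{eqn::Phi_ising}, and also $F(1)=\frac49I(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm::crossing}---Two free sides}
We return to the notation of Section \ref{sec::hsle}, with $\kappa=3$ and $\rho=-3/2$. By \eqref{eqn::Phi_ising}, we can factor $u=u_0\,p$, where
\[u_0(z,s)=\frac{z+\sqrt s}{z^{1/2}s^{1/8}(2+2\sqrt s)^{1/2}},\qquad p(z,s)=\frac1{I(1)}\Big(I(z)+\frac{3\Delta(z)^{2/3}}{z+\sqrt s}\Big).\]
Note that $p(z,z)=f_2(z)$, and that $p(z,s)\to1$ uniformly in $s$ as $z\to1$.

For $\lambda=(v,w,x,y)$ with $v<w<x<y$, let $\PP_\lambda$ be the law of $\lambda_t=(V_t,W_t,V^x_t,V^y_t)$ in Theorem \ref{thm::izyurov}. Let $\QQ_\lambda$ be the law of the solution of \eqref{eqn::sde} started from $\lambda$. We use the same symbol for a measure and for its expectation.

\begin{lemma}\label{lem::doob}
On the event that no two coordinates collide up to time $t$, the density of $\QQ_\lambda$ with respect to $\PP_\lambda$ at time $t$ is $p(Z_t,S_t)/p(Z_0,S_0)$.
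\end{lemma}
\begin{proof}
Fix $s$, and continue the identity $\LL u=0$ analytically in $z$ once around $1$. Both $I(z)-I(1)$ and $\Delta(z)^{2/3}$ are multiplied by $\omega=e^{4\pi\mathrm i/3}$. So $u$ becomes $(1-\omega)u_0+\omega u$, and it follows that $\LL u_0=0$. As in Proposition \ref{prop::mart}, $J_t^bu_0(Z_t,S_t)$ is then a positive local martingale for $\SLE_3(-3/2)$. With $z=(x-w)/(y-w)$ and $s=(x-v)/(y-v)$, we have
\[\frac{z+\sqrt s}{\sqrt z}=\frac{(x-w)+\sqrt s\,(y-w)}{\sqrt{(x-w)(y-w)}},\qquad\text{so that}\qquad D=-\frac{3/2}{w-v}+3\,\partial_w\log u_0.\]
Before a collision, $\PP_\lambda$ and $\QQ_\lambda$ are therefore $\SLE_3(-3/2)$ weighted by $J^bu_0$ and by $J^bu$, respectively. The ratio of these weights is $p$.
\end{proof}

To compute the crossing probability, we compare the conditioned and the unconditioned interface on a set of paths after which the crossing is almost certain.

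\begin{proof}[Proof of \eqref{eqn::f2}]
Let $\PP_\delta$ be the Ising measure and $\QQ_\delta=\PP_\delta[\,\cdot\cond\LC_\delta]$. Map $\Omega_\delta$ onto $(\HH;0,z_\delta,1,\infty)$, where $z_\delta\to z$. Let $W$ be the driving function of the interface from $x^L_\delta$, and let $(\LF_t)$ be its filtration. Times are rounded up to the end of a lattice step, which does not affect the limits below. Under $\QQ_\delta$, the law of $W$ converges to the law $\QQ$ of the solution of \eqref{eqn::sde}.

Set $N_t=\PP_\delta[\LC_\delta\cond\LF_t]$. We apply Proposition \ref{prop::rsw} to the two $\ominus$ arcs of the slit domain. As long as the interface has not reached $[z_\delta,\infty)$, it gives
\begin{equation}\label{eqn::N}
c_1(Z_t)\le N_t\le1,
\end{equation}
where $c_1$ is positive and non-decreasing, and $c_1(1-)=1$. Fix a small $\eps>0$. The constants in $O(\eps)$ below depend only on $z$.

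\smallbreak
\textit{First}, we run the curve for a short time, to separate $V$ from $W$. Choose $r>0$ and then $t_0>0$ small, so that $\QQ[\sup_{[0,t_0]}|W|<r]>1-\eps$ and the following holds for small $\delta$. Up to the time $\tau=t_0\wedge\inf\{t:|W_t|=r\}$, the hull avoids $[z/2,\infty)$, we have $Z_t\ge z/2$, and $|p(Z_t,S_t)-p(z,z)|\le\eps$. By Fubini's theorem, we may also assume that $\QQ[V_{t_0}=W_{t_0}]=0$.

There are then $r'>0$ and a continuous functional $\psi$ of $W|_{[0,t_0]}$, with values in $[0,1]$, such that $\QQ[\psi]\ge1-\eps$, and $\psi=0$ unless $\sup_{[0,t_0]}|W|<r$ and $W_{t_0}-V_{t_0}>r'$. Since $\psi$ is $\LF_\tau$-measurable, \eqref{eqn::N} gives
\begin{equation}\label{eqn::psi}
c_1(z/2)\,\PP_\delta[1-\psi]\le\PP_\delta[(1-\psi)N_\tau]\le\QQ_\delta[1-\psi]\le\eps+o(1).
\end{equation}
On $\{\psi>0\}$, the state $\lambda_{t_0}$ lies in a fixed compact subset $\LK$ of $\{v<w<x<y\}$.

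\smallbreak
\textit{Second}, we choose paths that make the crossing almost certain. Start from $\lambda\in\LK$ with the constant driving function $w$. No collision occurs, and
\[Z_t=\Big(\frac{(x-w)^2+4t}{(y-w)^2+4t}\Big)^{1/2}\longrightarrow1\quad\text{as }t\to\infty,\text{ uniformly on }\LK.\]
So we can choose $t_1$ large and $r''>0$ small with the following property. If $\sup_{[0,t_1]}|W-w|\le r''$, then the hull stays in a thin vertical rectangle away from $v,x,y$, and at time $t_1$ we have $c_1(Z)\ge1-\eps$ and $|p(Z,S)-1|\le\eps$.

Let $\varphi_0=(r''-\sup_{[0,t_1]}|W-w|)_+$. By Girsanov's theorem, $\PP_\lambda[\varphi_0]$ is positive and continuous on $\LK$. Put $\varphi=\varphi_0/\PP_\lambda[\varphi_0]$. We evaluate $\varphi$ at $\lambda=\lambda_{t_0}$ and on the path $(W_{t_0+t})_{t\le t_1}$. Then $\psi\varphi$ is a bounded continuous functional of $W$ and $z_\delta$.

By the domain Markov property and Theorem \ref{thm::izyurov}, $\PP_\delta[\varphi\cond\LF_{t_0}]\to1$ uniformly on $\{\psi>0\}$. Indeed, any sequence of slit domains with $\psi>0$ has a subsequence that converges in the Carath\'eodory sense, with five distinct marked points, and the theorem applies along it. Together with \eqref{eqn::N} and \eqref{eqn::psi}, this yields
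\begin{equation}\label{eqn::bayes}
\PP_\delta[\LC_\delta]\;\QQ_\delta[\psi\varphi]=\PP_\delta[\psi\varphi N_{t_0+t_1}]=1+O(\eps)+o(1).
\end{equation}

\smallbreak
\textit{Finally}, Lemma \ref{lem::doob} gives $\QQ_\lambda[\varphi]=(1+O(\eps))/p(Z_0,S_0)$ for $\lambda\in\LK$. By weak convergence and the Markov property,
\[\lim_{\delta\to0}\QQ_\delta[\psi\varphi]=\QQ\big[\psi\,\QQ_{\lambda_{t_0}}[\varphi]\big]=\frac{1+O(\eps)}{p(z,z)}.\]
We insert this into \eqref{eqn::bayes} and let $\eps\to0$, to obtain $\PP_\delta[\LC_\delta]\to p(z,z)=f_2(z)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm::crossing}---Three and four free sides}
We work in the coordinates $(\HH;0,z,1,\infty)$, in which the bottom is $[0,z]$, the top is $[1,\infty]$ and the left side is $[-\infty,0]$.

\begin{proof}[Proof of \eqref{eqn::f4}]
By Theorem \ref{thm::bdh}, the limit is $h(z;z,z)$. This equals $f_4(z)$ by Proposition \ref{prop::hitting}.
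\end{proof}

\begin{proof}[Proof of \eqref{eqn::f3}]
Let $\eta_\delta$ be the interface from $x^R_\delta$ to $x^L_\delta$. It is the outer boundary of the $\ominus$ cluster of the bottom. By Theorem \ref{thm::wu_ising}(b), it converges to an $\SLE_3(-3/2)$ curve $\eta$ from $z$ to $0$ with force point $z_+$.

We change the target to $\infty$ using \cite{SW}. The old target becomes a force point of weight $\kappa-6-\rho=-3/2$. So, until it hits $(-\infty,0]\cup[1,\infty)$, the curve $\eta$ is an $\SLE_3(-3/2;-3/2)$ with force points $(0;z_+)$. If it lands in $(-\infty,0]$, it cannot touch the top afterwards. By Proposition \ref{prop::hitting},
\begin{equation}\label{eqn::hit_top}
\PP[\eta\text{ hits the top}]=h(z;0,z)=f_3(z).
\end{equation}
On $\LC_\delta$, the curve $\eta_\delta$ reaches the top of $\Omega_\delta$. The portmanteau theorem thus gives $\limsup\PP_\delta[\LC_\delta]\le f_3(z)$.

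For the lower bound, fix a compact interval $A\subset(1,\infty)$, and let $r$ be half its distance to $1$. Let $z_A$ be the cross-ratio of the quad with bottom $[0,z]$ and top $A$. For small $\eps>0$, let $\tau$ be the first time at which $\eta_\delta$ is within $\eps$ of $A$. Applying \eqref{eqn::hit_top} to this quad gives $\liminf\PP_\delta[\tau<\infty]\ge f_3(z_A)$.

Suppose that $\tau<\infty$, and let $\xi\in A$ be the point closest to $\eta_\delta(\tau)$. If the curve has already touched the top, then $\LC_\delta$ holds. Otherwise the whole top lies on the boundary of the slit domain, because a landing on the left side would have shielded $A$. For each $r_1\in(2\eps,r)$, follow the half-circle of radius $r_1$ about $\xi$ from its right endpoint until it meets the curve. This arc joins the top to the $\ominus$ side of $\eta_\delta[0,\tau]$. Hence the extremal distance between the top and the $\ominus$ arc of the slit domain is at most $\pi/\log(r/2\eps)$. By Proposition \ref{prop::rsw},
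\[\liminf_{\delta\to0}\PP_\delta[\LC_\delta]\ge c\big(\pi/\log(r/2\eps)\big)\,f_3(z_A).\]
Let $\eps\to0$, and then let $A$ increase to $(1,\infty)$. Since $f_3$ is continuous, the proof is complete.
\end{proof}

\begin{remark}\label{rem::checks}
We record two checks, which are not used in the proofs. As $z\to0$, we have $f_j(z)\sim a_jz^{1/6}/I(1)$, where
\[a_2=3,\qquad a_3=\frac{\sqrt\pi\,\Gamma(7/4)}{\Gamma(5/4)},\qquad a_4=\frac34\int_0^1\frac{(2t-1)K(t)}{\sqrt{t(1-t)}}\,dt=\frac{6\pi^3}{\Gamma(1/4)^4}.\]
The integral reduces to \cite[7.132.1]{GR} after an integration by parts. In particular, $f_4$ has no term $z^{1/6}\log z$. Such a term is allowed by the equation of \cite{LSA}, but was not seen in their simulations. Moreover $a_3^2=a_2a_4$, as one expects if the two ends of a long rectangle decouple.

For rectangles whose ratio of height to width is $2/\sqrt3$, $4/\sqrt3$ and $4\sqrt3$, formula \eqref{eqn::f4} gives approximately $0.458$, $0.248$ and $0.0221$. The Monte Carlo values on the triangular lattice in \cite[Table 3]{LSA} are $0.4578$, $0.2484$ and $0.02218$.
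\end{remark}

\end{document}
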